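\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Burgess bounds for Asai $L$-functions]
{Burgess-type subconvexity bounds for $GL(4)\times GL(2)$ and $GL(4)$ $L$-functions of Asai type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F41, 11F70, 11M41}
\keywords{$GL(4)$; Asai $L$-function; twisted triple product; subconvexity bound; Burgess exponent; Kirillov model}

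\begin{abstract}
Let $\pi$ be a fixed cuspidal representation of $GL(2)$ over a real or imaginary quadratic field, of any level and archimedean type, and let $\As\pi$ be its Asai lift to $GL(4)$ over $\Q$. We prove that $L(1/2+it,\As\pi)\ll(1+|t|)^{3/4+\eps}$. If the central character of $\pi$ is trivial on the ideles of $\Q$, we also prove that $L(1/2,\As\pi\times u)\ll k^{3/2+\eps}$ for Hecke--Maass cusp forms $u$ for $SL(2,\mathbb Z)$ with Laplace eigenvalue $1/4+k^2$. These are the Burgess exponents in degrees four and eight. Both come from a moment bound of Lindel\"of strength over spectral intervals of length $T^{1/2}$. The main tool is a sharp bound for the fourth moment of integrals of a cusp form along a one-parameter unipotent flow, proved by induction on scales.
\end{abstract}

\maketitle

\section{Introduction}

An automorphic $L$-function of analytic conductor $C$ is $O(C^{1/4+\eps})$ on the critical line by convexity, and it is expected to be $O(C^\eps)$. Between these lie two benchmarks, the Burgess exponent $3/16$ and the Weyl exponent $1/6$. Few primitive $L$-functions of degree above two are known to reach either.

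Let $f$ be a fixed self-dual form on $GL(3)$, and $u$ a Maass form with Laplace eigenvalue $1/4+k^2$. Li \cite{Li} used a first moment over a short spectral interval to prove $L(1/2,f\times u)\ll k^{\vartheta+\eps}$ and $L(1/2+it,f)\ll(1+|t|)^{\vartheta/2+\eps}$ with $\vartheta=11/8$. McKee, Sun and Ye \cite{MSY} shortened the interval and obtained $\vartheta=4/3$. The exponent was then lowered to $5/4$ by Nunes \cite{Nu}, to $6/5$ by Lin, Nunes and Qi \cite{LNQ}, and to $8/7$ by Dasgupta, Leung and Young \cite{DLY}. The Burgess value would be $9/8$. For forms which are not self-dual see \cite{ALM} and \cite{Han}.

The first moment is useful there because $f$ is of orthogonal type. On $GL(4)$ there are two kinds of forms of orthogonal type: tensor products of two $GL(2)$ forms, and Asai lifts from quadratic fields. For the first kind Bernstein and Reznikov \cite{BR} broke convexity, and Blomer, Jana and Nelson \cite{BJN} reached the Weyl exponent; see also \cite{Boot}. These arguments treat the two $GL(2)$ factors separately, which cannot be done for the second kind. Li's route is not available either, since in degree four the Voronoi formula no longer shortens the sum produced by the Kuznetsov formula (cf.\ \cite[\S1.4]{BJN}). In this paper we prove the Burgess bound for the second kind.

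Let $E$ be a quadratic field. Let $\pi$ be a unitary cuspidal automorphic representation of $GL(2,\A_E)$ with central character $\omega$, and let $\omega_\Q$ be the restriction of $\omega$ to $\A_\Q^\times$. The Asai lift $\As\pi$ is automorphic on $GL(4,\A_\Q)$, and it is cuspidal if $\pi$ is neither dihedral nor a twist of its Galois conjugate \cite{Ra,Kr}.

\begin{theorem}\label{main}
Fix $E$ and $\pi$. For $T\geq2$ and $T^{1/2}\leq M\leq T$ we have
\begin{equation}\label{cont}
\int_T^{T+M}\Big|L\Big(\frac12+it,\As\pi\Big)\Big|^2dt\ll_{\pi,\eps}T^{1+\eps}M .
\end{equation}
Let $\{u_j\}$ be an orthonormal basis of Hecke--Maass cusp forms for $SL(2,\mathbb Z)$, with Laplace eigenvalues $1/4+t_j^2$, $t_j>0$. If $\omega_\Q$ is trivial, then in the same range
\begin{equation}\label{disc}
\sum_{T\leq t_j\leq T+M}\Big|L\Big(\frac12,\As\pi\times u_j\Big)\Big|\ll_{\pi,\eps}T^{1+\eps}M .
\end{equation}
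\end{theorem}

The sum in \eqref{disc} has about $TM$ terms, so the bound agrees with the Lindel\"of Hypothesis. Keeping one term gives the following.

\begin{cor}\label{cor1}
Suppose that $\omega_\Q$ is trivial. If $u$ is a Hecke--Maass cusp form for $SL(2,\mathbb Z)$ with Laplace eigenvalue $1/4+k^2$, $k>0$, then
\[
L\Big(\frac12,\As\pi\times u\Big)\ll_{\pi,\eps}k^{3/2+\eps}.
\]
\end{cor}

Here the conductor is $\asymp k^8$, and convexity gives $k^{2+\eps}$. We know of no subconvexity bound in the literature for this $L$-function in the $k$ aspect for general $\pi$. The usual passage from a short mean square to an individual value (cf.\ \cite{HB}), applied to \eqref{cont} for $\pi$ and $\bar\pi$, gives a bound in the $t$ aspect.

\begin{cor}\label{cor2}
For every $\pi$ and $|t|$ large,
\[
L\Big(\frac12+it,\As\pi\Big)\ll_{\pi,\eps}|t|^{3/4+\eps}.
\]
\end{cor}

No self-duality is needed here. Convexity gives $|t|^{1+\eps}$, and Nelson's general theorem on $GL(n)$ \cite{Ne} saves a small power of $|t|$. We do not reach the Weyl exponents $4/3$ and $2/3$ known for tensor products, and we do not improve the $GL(3)$ exponents quoted above.

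As in \cite{BR,Ve,MV}, we bound the moment by the integral of $|\varphi|^2$ over $PGL(2,\Q)\backslash PGL(2,\A_\Q)$, for suitable $\varphi\in\pi$. We use wave packets in the sense of Nelson and Venkatesh \cite{NV}, and average over a family of them. The averaged function is expanded spectrally over $E$ in the Kirillov model, in the manner of Blomer and Harcos \cite{BH}. Its spectral parameters go up to $U=T^{1/2}$, but they lie in a strip of bounded width. This strip contains about $U^3$ of the $U^4$ representations of that size.

The main new step is a sharp mean square bound for triple product coefficients on such a strip (Proposition \ref{strip}). We deduce it from a bound for the fourth moment of a long unipotent integral of a cusp form. Conversely, the strip bound at one scale controls the fourth moment at a larger scale. The two implications together force the exponent down to its optimal value. Self-improving inequalities of this general shape are familiar, for example from \cite{HB2}.

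Throughout, $\eps>0$ is arbitrarily small and $A$ is arbitrarily large, while $C$ and $c$ are suitable positive constants. Their values may change from line to line. Implied constants may depend on $\pi$, $\eps$ and $A$.

\section{A differential equation}

Fix $\mu\in\mathbb C$. Our integral kernels will be solutions of
\begin{equation}\label{ode}
g''(u)=\Big(\nu^2+\frac{4\mu^2-1/4}{\sinh^2u}\Big)g(u),
\end{equation}
and we need the classical estimates for them uniformly in $\nu$. Put $w=(1-e^{2u})^{-1}$. Then $d/du=2w(w-1)\,d/dw$ and $\sinh^{-2}u=4w(w-1)$. Hence $e^{\nu u}g$ satisfies a hypergeometric equation in $w$, and one solution of \eqref{ode} is
\begin{equation}\label{series}
R_\nu(u)=e^{-\nu u}\sum_{n\geq0}\frac{(\frac12+2\mu)_n(\frac12-2\mu)_n}{n!\,(1+\nu)_n}\,w^n .
\end{equation}
Let $u_0$ be large in terms of $\mu$, and let $\mathcal U=\{\re u\geq u_0-1,\ |\im u|\leq10\}$.

\begin{prop}\label{odeprop}
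{\rm(a)} If $\re\nu\geq0$ or $|\im\nu|\geq|\re\nu|$, then for $|w|\leq2/3$
\[
R_\nu(u)=e^{-\nu u}\Big(1+O\Big(\frac{|w|}{1+|\nu|}\Big)\Big).
\]
If $|\im\nu|\geq|\re\nu|$, the Wronskian of $R_\nu$ and $R_{-\nu}$ is $2\nu$.

{\rm(b)} If $\re\nu\geq\max(1/2,|\im\nu|)$, there is a solution $D_\nu(u)=e^{\nu u}(1+O(|\nu|^{-1}))$ on $\mathcal U$ such that $e^{-\nu u}D_\nu(u)\to1$ as $\re u\to\infty$. The Wronskian of $R_\nu$ and $D_\nu$ is $2\nu$.

{\rm(c)} If $|\nu|\leq1$ and $|\re\nu|\leq7/64$, every solution satisfies
$g(u)\ll(|g(u_0)|+|g'(u_0)|)e^{\re u/8}$ on $\mathcal U$.
\end{prop}

\begin{proof}
In (a) we have $|l+\nu|\geq\max(l,|\nu|)/\sqrt2$ for all $l\geq1$. So for $n\geq1$ the $n$th term of the sum in \eqref{series} is $O((1+|\nu|)^{-1}n^C(\sqrt2|w|)^n)$. The Wronskian is computed at $u=+\infty$.

In (b) take
\[
D_\nu(u)=2\nu R_\nu(u)\int_{u_0-21}^uR_\nu(\xi)^{-2}d\xi
\]
along the straight segment. There $\re(\nu(u-\xi))\gg|\nu||u-\xi|$, and $R_\nu(\xi)^{-2}=e^{2\nu\xi}(1+O(|\nu|^{-1}e^{-2\re\xi}))$ by (a). The assertions follow.

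In (c) the equation without the potential has a propagator of size $O(e^{s/8})$ over a distance $s$. The potential is integrable, so Gronwall's inequality applies.
\end{proof}

By Cauchy's formula, the bounds for $e^{\nu u}R_\nu$, $e^{-\nu u}D_\nu$ and $g$ also hold for their derivatives on slightly smaller sets. For oscillatory integrals we only need repeated integration by parts and the second derivative test \cite[Chapter 5]{Hu}.

\section{Background on automorphic forms}

Write $E_\infty=E\otimes\R=\R[\delta]$, with $\delta^2=1$ if $E$ is real and $\delta=i$ if $E$ is imaginary. Put $\iota=1$ or $\iota=i$ accordingly. For $x=x'+\delta x''\in E_\infty$ let
\[
x_1=x'+\iota x'',\qquad x_2=x'-\iota x'',\qquad Nx=x_1x_2,\qquad\psi(x)=e^{2ix''}.
\]
Elements of the sector $\cS=\{|x''|<|x'|/2\}$ are written $x=\pm r(x)e^{\delta\theta(x)}$, with $r(x)=\sqrt{Nx}$. A unitary character $\chi$ of $E_\infty^\times$ has two real \emph{frequencies} $\alpha$ and $\beta$, defined by
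\[
\chi(re^{\delta\theta})=r^{i\alpha}e^{i\beta\theta}.
\]
Let $\mathfrak g$ and $\mathfrak h$ be the Lie algebras of $G=PGL(2,E_\infty)$ and $PGL(2,\R)$. We use the matrices
$n(b)=\big(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\big)$,
$n^-(s)=\big(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\big)$ and
$a(y)=\big(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\big)$.
The bound $7/64$ towards the Ramanujan conjecture \cite{BB} is used at all places.

\subsection{The Kirillov model}
Fix a vector in the finite part of $\pi$, invariant under an open compact subgroup $\mathcal K$. A smooth vector $v\in\pi_\infty$ then gives a cusp form $\varphi_v$. It also has a $\psi$-Whittaker function $\mathcal W_v$. Put
\[
X=PGL(2,E)\backslash PGL(2,\A_E)/\mathcal K,\qquad X_\Q=PGL(2,\Q)\backslash PGL(2,\A_\Q).
\]
Choose a branch of $\omega_\infty^{1/2}$ on $\cS$. We identify $v\in C_c^\infty(\cS)$ with the vector for which $\mathcal W_v(a(y))=\omega_\infty^{1/2}(y)v(y)$. Then $\|v\|^2=\int|v(y)|^2dy/|Ny|$ and $n(b)v(y)=\psi(by)v(y)$. For real $r\neq0$ we have $a(r)v(y)=v(ry)$, up to a constant of modulus one on each half of $\cS$.

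The complexification of $\mathfrak g$ is a sum of two copies of $\mathfrak{sl}_2$, indexed by $k=1,2$. Let $\mathsf e_k,\mathsf a_k,\mathsf f_k$ be their usual bases, with $\mathsf a_k=\mathrm{diag}(\frac12,-\frac12)$. Then $\mathfrak h$ is spanned by $\mathsf e_1+\mathsf e_2$, $\mathsf a_1+\mathsf a_2$ and $\mathsf f_1+\mathsf f_2$. The Casimir element $\Omega_k=\mathsf a_k^2-\mathsf a_k+\mathsf e_k\mathsf f_k$ acts on $\pi_\infty$ and on $\bar\pi_\infty$ by the same scalar $c_k=\mu_k^2-1/4$. With $\kappa_1=-\kappa_2=i/\iota$ it follows that
\[
\mathsf e_k=\kappa_ky_k,\qquad\mathsf a_k=y_k\partial_{y_k},\qquad\mathsf f_k=\kappa_k^{-1}\big(c_k/y_k-y_k\partial_{y_k}^2\big).
\]
The same formulas hold on $\bar\pi_\infty$ with $-\kappa_k$ in place of $\kappa_k$.

We regard $\Psi(y,z)\in C_c^\infty(\cS\times\cS)$ as a vector in $\pi_\infty\hat\otimes\bar\pi_\infty$, and we always write
\[
y=x+h/2,\qquad z=x-h/2,\qquad\zeta=2x/h .
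\]
In these coordinates
\begin{equation}\label{lie}
\begin{gathered}
\mathsf e_k=\kappa_kh_k,\qquad\mathsf a_k=x_k\partial_{x_k}+h_k\partial_{h_k},\\
\mathsf f_k=-\kappa_k^{-1}\Big(2x_k\partial_{x_k}\partial_{h_k}+h_k\partial_{h_k}^2+\frac{h_k}4\partial_{x_k}^2+\frac{c_kh_k}{y_kz_k}\Big),
\end{gathered}
\end{equation}
and hence, at fixed $h$,
\begin{equation}\label{casimir}
\Omega_k=(\zeta_k^2-1)\partial_{\zeta_k}^2-\frac{4c_k}{\zeta_k^2-1}.
\end{equation}
Only a local branch of $\omega_\infty^{1/2}(y/z)$ enters the identification of tensors with functions. So these formulas are valid locally on all of $E_\infty^\times\times E_\infty^\times$.

\subsection{Spectral expansion}
The map $v\otimes\bar v'\mapsto\varphi_v\bar\varphi_{v'}$ extends to a continuous $G$-map $\Psi\mapsto F_\Psi$ into the rapidly decreasing functions on $X$. The supremum of $|F_\Psi|$ is bounded by a fixed Sobolev norm of $\Psi$. Write $F_\Psi=F_\Psi^0+F_\Psi^1$, where $F_\Psi^0$ is the projection to the finitely many one-dimensional representations in $L^2(X)$. Thus $\|F_\Psi^0\|_\infty\ll\|F_\Psi\|_1$.

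Let $\tau$ run, with multiplicity, over the archimedean components of the cuspidal and continuous spectrum of $L^2(X)$, and let $d\tau$ be the spectral measure. Let $|Nh|^{1/2}W_\tau(h)$ be the Kirillov function of the $\tau$-component of $F_\Psi$. By Parseval's formula,
\begin{equation}\label{parseval}
\langle n(b)F^1_\Psi,F^1_\Psi\rangle=\int\!\!\int_{E_\infty}\psi(bh)|W_\tau(h)|^2dh\,d\tau .
\end{equation}

The distribution $\Psi\mapsto W_\tau(1)$ is annihilated by $h_1-1$ and $h_2-1$. So it is a distribution in $\zeta$ applied to the restriction of $\Psi$ to $h=1$. Write it as $g_\tau(\zeta)|N(\zeta^2-1)|^{-3/4}d\zeta$. By equivariance under $a(h)$, and after rescaling $g_\tau$ by an absolute constant,
\begin{equation}\label{kernel}
W_\tau(h)=\int_{E_\infty}\Psi(y,z)\,g_\tau(2x/h)\,|N(yz)|^{-3/4}dx .
\end{equation}
Let $\nu_k^2-1/4$ be the eigenvalue of $\Omega_k$ on $\tau$, and put $|\nu|=|\nu_1|+|\nu_2|$. The operator \eqref{casimir} is symmetric for the measure $d\zeta/|N(\zeta^2-1)|$, so $|N(\zeta^2-1)|^{1/4}g_\tau$ is an eigenfunction of it. With $\pm\zeta_k=\cosh u_k$, this says that $g_\tau$ satisfies \eqref{ode} in each variable $u_k$, with parameters $\mu_k,\nu_k$. In particular $g_\tau$ is real analytic on $\{|\zeta_1|,|\zeta_2|>1\}$ if $E$ is real, and locally on $\mathbb C\setminus\{\pm1\}$ if $E$ is imaginary.

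Define $\rho$ by $\zeta=(\rho+\rho^{-1})/2$ and $|\rho_k|>1$. When $y$ and $z$ lie in the right half of $\cS$,
\begin{equation}\label{rho}
\rho=q/h,\qquad q=(\sqrt y+\sqrt z)^2,\qquad\partial_x\log q=(yz)^{-1/2}.
\end{equation}
If $E$ is imaginary, the functions $A_\chi$ below are defined on the covering $|\arg\rho|<9$. This suffices, since $\arg\rho$ varies by less than $2$ in each integral over $x$.

\begin{lemma}\label{amp}
There is a constant $\rho_0$ such that for $|\rho_1|,|\rho_2|\geq\rho_0$ each $g_\tau$ is a sum of at most four terms
\begin{equation}\label{expansion}
g_\tau=\sum_\chi\chi(\rho)A_\chi(\rho),
\end{equation}
with unitary characters $\chi$. Each term has a size $a_\chi\geq0$ and is either \emph{regular} or \emph{exceptional}, and the following hold.

{\rm(i)} For each invariant differential operator $\mathcal D$ on $E_\infty^\times$, we have $\mathcal DA_\chi\ll_{\mathcal D}a_\chi$ for regular terms and $\mathcal DA_\chi\ll_{\mathcal D}a_\chi|N\rho|^{1/8}$ for exceptional terms. Exceptional terms have $|\alpha|=|\beta|$.

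{\rm(ii)} Let $\m$ be the measure on the $(\alpha,\beta)$-plane given by $\int f\,d\m=\int\sum_\chi a_\chi^2f(\alpha,\beta)\,d\tau$. Then $\int(1+|\alpha|+|\beta|)^{-C}d\m<\infty$.

{\rm(iii)} If $\tau$ has regular terms, their frequencies are $\pm(\alpha,\beta)$ for imaginary $E$, and $\pm(\alpha,\beta),\pm(\beta,\alpha)$ for real $E$. They have a common size $a_\tau$. Moreover $A_\chi=b_\chi+O(a_\tau/\min|\nu_k|)$, where $b_\chi$ is locally constant and $\max(|b_\chi|,|b_{\chi^{-1}}|)=a_\tau$.

{\rm(iv)} If $E$ is imaginary and $\tau$ has regular terms with $|\alpha|\geq|\beta|$, then it has no exceptional term. In this case \eqref{expansion}, {\rm(i)} and {\rm(iii)} persist in a fixed neighbourhood of $\rho=i$.
\end{lemma}

\begin{proof}
Let $\|g_\tau\|$ be the $C^2$ norm of $g_\tau$ on a fixed compact neighbourhood of $\{|\rho_1|=|\rho_2|=e^{u_0}\}$. Apply \eqref{parseval} with $\Psi$ a fixed cutoff times a plane wave. Since $\|F_\Psi\|_2$ is polynomially bounded in the frequency of the wave, some local Sobolev norm of $g_\tau$ of negative order is square integrable in $\tau$. Elliptic regularity then gives
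\begin{equation}\label{apriori}
\int\|g_\tau\|^2(1+|\nu|)^{-C}d\tau<\infty .
\end{equation}
In each case below $a_\chi\ll\|g_\tau\|(1+|\alpha|+|\beta|)^A(1+|\nu|)^{-A}$. So (ii) will follow from \eqref{apriori}.

\emph{Real $E$.} Invariant trilinear forms on $GL(2,\R)$ are unique up to scalars \cite{Pr,Lo}. Hence $g_\tau=g_1(\zeta_1)g_2(\zeta_2)$. Consider one real place. After a twist, the central character of $\pi$ there is $\sgn^\eta$, and $\bar\pi\cong\pi\otimes\sgn^\eta$. The maps
\[
\Psi(y,z)\mapsto\sgn(yz)^\eta\,\Psi(-z,-y),\qquad\Psi(y,z)\mapsto\overline{\Psi(z,y)}
\]
commute with the group action. So does $W(h)\mapsto\overline{W(-h)}$ on $\tau$. By uniqueness, $g_k(-\zeta)=\pm g_k(\zeta)$ for $|\zeta|>1$, and $\overline{g_k(-\zeta)}$ is proportional to $g_k(\zeta)$. Thus $g_k$ is a constant multiple of a real function on $\zeta>1$. There are three possibilities.

First, let $\nu_k$ be imaginary with $|\nu_k|\geq1$. Then $R_{-\nu_k}=\overline{R_{\nu_k}}$, so $g_k=bR_{\nu_k}+b'R_{-\nu_k}$ with $|b|=|b'|$. Taking Wronskians at $u_0$ gives $|b|\ll\|g_k\|$. By Proposition \ref{odeprop}(a) we obtain two terms, with characters $|\rho_k|^{\pm\nu_k}$ and size $|b|$.

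Second, let $\tau$ be any other principal or complementary series at this place. By Proposition \ref{odeprop}(c) we obtain one term, with the trivial character, size $\|g_k\|$ and growth $|\rho_k|^{1/8}$.

Third, let $\tau$ be a discrete series at this place, so that $\nu_k\geq1/2$. If $D_{\nu_k}$ occurred in $g_k$, then \eqref{kernel} would give $W_\tau(h)\gg|h_k|^{-\nu_k}$ as $h_k\to0$ for a suitable $\Psi$. This contradicts $W_\tau\in L^2$. So $g_k$ is a multiple of $R_{\nu_k}$. For $|\rho_k|\geq e^{u_0+2}$ it is one term, with the trivial character and size $e^{-\nu_k}\|g_k\|$.

Now multiply the two expansions. We call the terms regular if the first possibility occurs at both places. Otherwise $\chi$ is trivial at one place, so that $|\alpha|=|\beta|$.

\emph{Imaginary $E$.} Here $u_1=u=\log\rho$ and $u_2=\bar u$. If $\tau$ is spherical with $|\nu_1|<1$, then $g_\tau$ is a single exceptional term with $\chi=1$, by Proposition \ref{odeprop}(c). In all other cases $\tau$ is induced from a unitary character $\chi$, and we may take
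\[
\nu_1=(i\alpha+\beta)/2,\qquad\nu_2=(i\alpha-\beta)/2,\qquad\beta\in\mathbb Z_{\geq0}.
\]

Suppose that $|\alpha|\geq\beta$, so that $|\alpha|\geq1$. Expand $g_\tau$ in the four products $R_{\pm\nu_1}(u)R_{\pm\nu_2}(\bar u)$. Those with unlike signs have monodromy $e^{\pm2\pi\alpha}\neq1$ around $\rho=\infty$, so they do not occur. The other two are regular terms with characters $\chi^{\pm1}$, and their coefficients are $O(\|g_\tau\|)$ by Wronskians. We have $|w|\leq1/2$ on the ray from $\rho=i\infty$ to $\rho=i$. So (iv) follows by analytic continuation.

Suppose that $\beta>|\alpha|$. Expand $g_\tau$ in products of $R_{\nu_1}(u),D_{\nu_1}(u)$ with $R_{-\nu_2}(\bar u),D_{-\nu_2}(\bar u)$. The product $DD$ would give $W_\tau(h)\gg|h|^{-\beta}$ as $h\to0$ in a sector. As $\beta\geq1$, this is not square integrable, so $DD$ does not occur. The products $DR$ and $RD$ are regular terms with characters $\chi^{\pm1}$. By Wronskians at $u_0$, their coefficients are $O(\|g_\tau\|)$, and the term $RR$ is $O(\|g_\tau\|e^{-\beta(\re u-u_0-10)})$ on $\mathcal U$. For $|\rho|\geq e^{u_0+12}$ the latter is an exceptional term with $\chi=1$ and size $e^{-\beta}\|g_\tau\|$.
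\end{proof}

\subsection{Periods}
For $t,s\in\R$ and $\eta\in\{0,1\}$ put
\[
J_{t,\eta}v(s)=\int_{\R^\times}\mathcal W_v(a(y)n^-(s))\sgn(y)^\eta|y|^{-1/2+it}d^\times y .
\]
For real $y$ we have $\mathcal W_v(a(y))\ll\min(|y|^{3/4},|y|^{-1})$, with a fixed Sobolev norm of $v$ as the constant \cite[\S3.2]{MV}. Hence $J_{t,\eta}v(s)$ is bounded by such a norm, uniformly for $t\in\R$ and $|s|\leq1$. We write $\|J_{t,\eta}v\|$ for its norm in $L^2(\R,ds)$, and $\eta_j$ for the parity of $u_j$.

\begin{lemma}\label{period}
There is a finite set of choices for the finite component of $\varphi_v$ such that, summing over these choices, we have for all $v$
\begin{align*}
\sum\int_{X_\Q}|\varphi_v|^2\gg{}&\int_0^\infty\frac{|L(\frac12+it,\As\pi)|^2}{|L(1+2it,\omega_\Q)|^2}\|J_{t,0}v\|^2dt\\
&+\sum_j\frac{|L(\frac12,\As\pi\times u_j)|}{L(1,\Ad u_j)}\|J_{t_j,\eta_j}v\|^2 .
\end{align*}
The last sum is present only when $\omega_\Q$ is trivial.
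\end{lemma}

\begin{proof}
We apply Bessel's inequality to the restriction of $\varphi_v$ to $GL(2,\A_\Q)$. Use an additive character of $\A_E$ which is trivial on $E+\A_\Q$. At infinity it is a real dilate of $\psi$, and the dilation only affects constants. Let $S$ be the finite set of primes at which $E$, $\pi$ or this character ramifies. For $f$ in a principal series of $GL(2,\Q_p)$ with central character inverse to that of $\pi$, put
\[
Z_p(\mathcal W,f)=\int_{N(\Q_p)\backslash PGL(2,\Q_p)}\mathcal W(g)f(g)\,dg .
\]
At $p=\infty$ this equals $\int J_{t,\eta}v(s)f(n^-(s))ds$. So the sum of $|Z_\infty|^2$ over an orthonormal basis of vectors $f$ is $\|J_{t,\eta}v\|^2$, up to a constant.

For $p\in S$ choose $\mathcal W_p$ so that $\mathcal W_p(a(y))$, $y\in\Q_p^\times$, is the characteristic function of $\mathbb Z_p^\times$. Choose $f_p$ so that $f_p(n^-(s))$ is the characteristic function of a fixed small neighbourhood of $0$. If the first inducing character is unramified, then $Z_p(\mathcal W_p,f_p)$ is a nonzero constant independent of that character.

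Consider the Eisenstein series induced from $(|\cdot|^{it},\omega_\Q^{-1}|\cdot|^{-it})$. By Asai's unfolding \cite{As,Fl}, its integral against $\varphi_v$ is a constant multiple of
\[
\frac{L^S(\frac12+it,\As\pi)}{L^S(1+2it,\omega_\Q)}\prod_{p\in S\cup\{\infty\}}Z_p .
\]
The missing Euler factors are $\asymp1$. This gives the first term.

Now let $\omega_\Q$ be trivial, and let $\phi$ be a factorizable unit vector, unramified outside $S$, in the representation $\sigma$ generated by $u_j$. Ichino's formula \cite{Ic} states that
\[
\Big|\int_{X_\Q}\varphi_v\phi\Big|^2=c\,\frac{L^S(\frac12,\As\pi\times u_j)}{L^S(1,\Ad u_j)}\prod_{p\in S\cup\{\infty\}}I_p ,
\]
where $c>0$ is independent of $j$, and $I_p$ is the integral over $PGL(2,\Q_p)$ of the product of the two local matrix coefficients. Every $\sigma_p$ is a principal series, and $3\cdot7/64<1/2$. In this situation
\begin{equation}\label{local}
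\int_{PGL(2,\Q_p)}\langle g\mathcal W,\mathcal W'\rangle\,(gf,\tilde f)\,dg=c_p\,Z_p(\mathcal W,f)\,Z_p(\overline{\mathcal W'},\tilde f)
\end{equation}
for $\tilde f$ in the dual principal series, with $c_p>0$ independent of $\sigma_p$. See \cite[Lemma 3.4.2]{MV} for the split case and \cite{CC} in general. The identity comes from integrating first over $N(\Q_p)$: by Fourier inversion, this restricts the Kirillov inner product to $\Q_p^\times$.

At infinity \eqref{local} says that $I_\infty=c_\infty|Z_\infty|^2$. For $p\in S$, it shows with the above choices that the Hermitian form $I_p$ has rank exactly one on the vectors of a certain fixed level. Its trace there is nonzero and depends continuously on the Satake parameter of $u_j$, which lies in a compact set. So the trace is $\gg1$ in absolute value. Summing over orthonormal bases gives the second term.
\end{proof}

\section{Estimates for a fourth moment}

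Fix a nonzero smooth function $V\geq0$ supported in $[1,1+c]$, with $c$ small in terms of $\rho_0$. Fix a smooth $V_0\geq0$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. For large $K$ put
\[
v_K(y)=K^{1/2}V(y'/K)V_0(y''),\qquad B(K)=\int_X|\varphi_{v_K}|^4 .
\]
Then $\|v_K\|\asymp1$, and $1\ll B(K)\ll K^C$ by Sobolev's inequality. Formula \eqref{split} below shows that $\varphi_{v_K}$ is, up to translation, a normalized integral of length $K$ of a fixed cusp form along $n(\R)$. The goal of this section is the following.

\begin{prop}\label{strip}
We have $B(K)\ll K^\eps$. For $A$ large,
\[
\int\Big(1+|\beta|+\frac{|\alpha|}K\Big)^{-A}d\m\ll K^{1+\eps}.
\]
\end{prop}

We first bound $\m$ in terms of $B$.

\begin{lemma}\label{lower}
For large $K$ and $1\leq J\leq K^{1/10}$,
\[
\m\big(|\alpha|\leq J,\ K\leq|\beta|\leq2K\big)+\m\big(|\beta|\leq J,\ K\leq|\alpha|\leq2K\big)\ll J^4KB(K).
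\]
\end{lemma}

\begin{proof}
Only regular terms contribute to the left side, and they have $|\nu_1|,|\nu_2|\asymp K$. For $b,\tilde b\in E_\infty$ take $\Psi=n(b)v_K\otimes\overline{n(\tilde b)v_K}$. By Cauchy's inequality, $\|F_\Psi\|_2^2\leq B(K)$.

Use the coordinates $(y'/K,y'',z'/K,z'')\in\R^4$. For a suitable fixed $\phi\in C_c^\infty((0,\infty))$, formula \eqref{kernel} gives
\[
\int W_\tau(h)\phi(h'/K)\,dh=\int_{\R^4}P\,g_\tau\,\psi(by-\tilde bz).
\]
Here $P$ has fixed compact support and bounded derivatives, and $P\gg1$ on a fixed box. The variable $h$ ranges over a set of measure $O(K)$. As $b$ and $\tilde b$ vary, $\psi(by-\tilde bz)$ runs over all characters of $\R^4$. So \eqref{parseval} yields
\begin{equation}\label{fourier}
\int|\widehat{Pg_\tau}(\xi)|^2d\tau\ll KB(K)\qquad(\xi\in\R^4).
\end{equation}

Let $\tau$ have a term $\chi$ with $|\alpha|\leq J$ and $K\leq|\beta|\leq2K$. On the support of $P$, the point $\rho$ is within $O(1/K)$ of a fixed compact subset of $(\rho_0,\infty)$. The functions $\log r(\rho)$ and $K\theta(\rho)$ have bounded derivatives, and $\partial_y\log\rho=-h^{-1}\sqrt{z/y}$. Therefore $\chi(\rho)$ has gradient $O(J)$. As a function of $y''$ alone, it is a constant times $e^{i\lambda y''}(1+O(1/K))$ with $|\lambda|\asymp1$. The functions $e^{\pm i\lambda y''}$ are uniformly linearly independent on a fixed interval. By Lemma \ref{amp}(i) and (iii), the function
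\[
Q=P\cdot\big(\chi A_\chi+\chi^{-1}A_{\chi^{-1}}\big)
\]
satisfies $\|Q\|_2\gg a_\tau$ and $\|\nabla Q\|_2\ll Ja_\tau$. By Plancherel's theorem,
\[
\int_{|\xi|\leq CJ}|\widehat Q(\xi)|^2d\xi\gg a_\tau^2 .
\]

It remains to discard the other terms of \eqref{expansion}. If $E$ is real, they oscillate with frequency $\gg K$ in $y'/K$. Their Fourier transforms are then $O(a_\tau K^{-A})$ for $|\xi|\leq CJ$. If $E$ is imaginary, there is at most one other term. It has $\chi=1$, so its squared $L^2$ norm has integral $O(1)$ over $\tau$ by Lemma \ref{amp}(ii). Integrating \eqref{fourier} over $|\xi|\leq CJ$ now bounds the first measure in the lemma.

For real $E$ the second measure equals the first, by Lemma \ref{amp}(iii). For imaginary $E$, replace $v_K$ by $a(-1)v_K$ in the second factor of $\Psi$, and omit $\phi$. Then \eqref{fourier} still holds. Now $\zeta$ is close to $0$ and within $O(1/K)$ of the real axis. So $\rho=\zeta+i\sqrt{1-\zeta^2}$ is close to $i$, and Lemma \ref{amp}(iv) applies. This time $\arg\rho$ and $K\log|\rho|$ have bounded derivatives, and $|\partial_{y''}K\log|\rho||\asymp1$. The same argument goes through with $\alpha$ and $\beta$ interchanged.
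\end{proof}

Suppose that
\begin{equation}\label{hyp}
B(K)\ll K^\gamma
\end{equation}
for some $\gamma>0$ and all large $K$. Then, for $A$ large,
\begin{equation}\label{weighted}
\int\Big(1+|\alpha|+\frac{|\beta|}K\Big)^{-A}d\m+\int\Big(1+|\beta|+\frac{|\alpha|}K\Big)^{-A}d\m\ll K^{1+\gamma}.
\end{equation}
Indeed, in the first integral the region $1+|\alpha|\gg|\beta|^{1/10}$ contributes $O(1)$ by Lemma \ref{amp}(ii). On the rest we sum Lemma \ref{lower} over dyadic ranges. The second integral is treated in the same way.

\begin{lemma}\label{corr}
Assume \eqref{hyp}, and let $F=|\varphi_{v_K}|^2$. For real $b$,
\[
\langle n(b)F,F\rangle\ll1+K^\gamma\big((1+|b|)^{-2}+K^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $\Psi=v_K\otimes\bar v_K$. The part $F^0_\Psi$ contributes $O(1)$. The function $W_\tau$ is supported in $|h'|\leq K$, $|h''|\leq2$. By \eqref{kernel}, \eqref{rho} and \eqref{expansion},
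\[
W_\tau(h)=\frac1K\sum_\chi\chi^{-1}(h)G_\chi(h),\qquad
G_\chi(h)=K\int\Psi(y,z)\chi(q)A_\chi(q/h)\frac{dx}{|N(yz)|^{3/4}} .
\]
The functions $\log r(q)$ and $K\theta(q)$ have bounded derivatives in $(x'/K,x'',h'')$. By \eqref{rho}, their Jacobian with respect to $(x'/K,x'')$ is $\asymp1$. Put $\Delta_\chi=1+|\alpha|+|\beta|/K$. Integration by parts in $(x'/K,x'')$ gives
\begin{equation}\label{Gbound}
G_\chi(h)\ll a_\chi\Delta_\chi^{-A}
\end{equation}
for regular terms. The same bound holds for the derivatives in $h''$ when $|h'|\geq K^{1/2}$.

For exceptional terms, \eqref{Gbound} has an extra factor $(K^2/|Nh|)^{1/8}$. The square of this factor has integral $O(K)$ over the support. Since $|\alpha|=|\beta|$, Lemma \ref{amp}(ii) shows that these terms have squared norm $O(1/K)$ in $L^2(dh\,d\tau)$. The regular terms have squared norm $O(K^\gamma)$ by \eqref{weighted}. So the products in \eqref{parseval} which involve an exceptional term contribute $O(K^{\gamma-1/2})$. So do the regular terms in the range $|h'|\leq K^{1/2}$.

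For $|h'|>K^{1/2}$ we have $\log r(h)=\log|h'|+O(1/K)$ and $\theta(h)=h''/h'+O(1/K)$. The errors obey the same bounds after differentiation in $h''$. Let $\chi$ and $\tilde\chi$ be regular terms of $\tau$, possibly equal, and put $\beta_0=\beta-\tilde\beta$. Two integrations by parts give
\[
\int e^{2ibh''}(\chi^{-1}\tilde\chi)(h)\,G_\chi(h)\overline{G_{\tilde\chi}(h)}\,dh''
\ll\frac{a_\tau^2(\Delta_\chi\Delta_{\tilde\chi})^{-A}}{(1+|2b-\beta_0/h'|)^2}.
\]
We claim that
\[
\int_{|h'|\leq K}\frac{dh'}{(1+|2b-\beta_0/h'|)^2}\ll\frac{K+|\beta_0|}{(1+|b|)^2}.
\]
This is clear for $|b|\leq1$, and on the set where $|2b-\beta_0/h'|\geq|b|$. On the remaining set substitute $\xi=\beta_0/h'$, and note that $|\xi|\asymp|b|$.

Since $K+|\beta_0|\ll K\Delta_\chi\Delta_{\tilde\chi}$, this range contributes
\[
\ll K^{-1}(1+|b|)^{-2}\int\Delta_\chi^{-A}d\m\ll K^\gamma(1+|b|)^{-2}
\]
to \eqref{parseval}.
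\end{proof}

\begin{proof}[Proof of Proposition \ref{strip}]
Assume \eqref{hyp}. Write $V_0(y'')=\int_\R\widehat V_0(s)e^{2isy''}ds$. For $L\geq2$ we have $V_0(y''/L)=1$ on the support of $V_0$. Hence, up to a constant of modulus one,
\begin{equation}\label{split}
v_{KL}=L^{1/2}\,a(1/L)\int_\R\widehat V_0(s)\,n(Ls)v_K\,ds .
\end{equation}
We square the corresponding cusp form, and apply Minkowski's inequality in $L^2$ and Lemma \ref{corr}. This gives
\begin{align*}
B(KL)^{1/2}&\leq L\iint|\widehat V_0(s)\widehat V_0(\tilde s)|\,\langle n(L(s-\tilde s))F,F\rangle^{1/2}ds\,d\tilde s\\
&\ll L+K^{\gamma/2}\big(\log L+LK^{-1/4}\big).
\end{align*}
Take $L=K^\kappa$ with $\kappa=\min(\gamma/2,1/4)$. Then $B(K^{1+\kappa})\ll K^\gamma\log^2K$. So \eqref{hyp} also holds with any exponent greater than $\gamma/(1+\kappa)$. As \eqref{hyp} holds for some $\gamma$, the infimum of the admissible exponents is $0$. The second assertion now follows from \eqref{weighted}.
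\end{proof}

\section{Estimates for the restriction to $X_\Q$}

Let $T$ be large and $U=T^{1/2}$. Let $\cC$ be the class of functions
\begin{equation}\label{class}
\Psi(y,z)=\exp\Big(-\frac{iTh'}{r(x)}\Big)P\Big(\frac xT,\frac{h'}U,h''\Big).
\end{equation}
Here $P$ is smooth, with fixed compact support on which $x/T$ lies in the right half of $\cS$. It may depend on $T$, but each of its derivatives is bounded independently of $T$. The phase is chosen to make the next lemma true.

\begin{lemma}\label{stable}
The class $\cC$ is preserved by $\mathfrak h$ and by $U^{-1}\mathfrak g$.
\end{lemma}

\begin{proof}
Write $O(Z)$ for $Z$ times an operator which preserves $\cC$. Put $\lambda=T/r(x)$ and $\mathsf d=(2\iota)^{-1}\partial_{h''}$. Then $\lambda$ and $\mathsf d$ are $O(1)$, and $h'=O(U)$. With the upper sign for $k=1$ and the lower sign for $k=2$, we have on $\cC$
\[
h_k=h'+O(1),\qquad x_k\partial_{x_k}=\frac{i\lambda h'}2+O(1),\qquad\partial_{h_k}=-\frac{i\lambda}2\pm\mathsf d+O(U^{-1}).
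\]
Inserting this in \eqref{lie} gives
\[
\mathsf e_k=\pm\kappa_1h'+O(1),\qquad\mathsf a_k=\pm h'\mathsf d+O(1),\qquad\mathsf f_k=\mp\frac{h'}{\kappa_1}\Big(\mathsf d^2+\frac{\lambda^2}4\Big)+O(1).
\]
Each of these is $O(U)$, and the main terms cancel in the sums over $k$.
\end{proof}

\begin{lemma}\label{variance}
For $\Psi\in\cC$ we have $\|F_\Psi^1\|_2^2\ll U^{-3+\eps}$.
\end{lemma}

\begin{proof}
Insert \eqref{expansion} in \eqref{kernel}, and put $x=Te^{\sigma+\delta\theta}$. We have $q=4x(1+O(1/T))$, and the error obeys the same bound after differentiation in $\sigma$ and $\theta$. Up to a factor of modulus one, the term $\chi$ contributes
\[
\frac1T\iint P_h(\sigma,\theta)\,\chi\Big(\frac q{4x}\Big)A_\chi\Big(\frac qh\Big)\exp\big(i\alpha\sigma+i\beta\theta-ih'e^{-\sigma}\big)\,d\sigma\,d\theta
\]
to $W_\tau(h)$. Here $P_h$ has fixed compact support and bounded derivatives. It vanishes unless $h'\ll U$ and $h''\ll1$.

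If $|\alpha|+|\beta|\geq CU$, integration by parts saves any power of $|\alpha|+|\beta|$. Otherwise $\chi(q/4x)$ has bounded derivatives. We then integrate by parts in $\theta$ and apply the second derivative test in $\sigma$. In both cases a regular term is
\[
\ll\frac{a_\chi}{T(1+|h'|)^{1/2}}\Big(1+|\beta|+\frac{|\alpha|}U\Big)^{-A}.
\]
By \eqref{parseval} and Proposition \ref{strip}, the regular terms contribute $O(T^{-2}U^{1+\eps})=O(U^{-3+\eps})$.

For an exceptional term the bound has an extra factor $(T^2/|Nh|)^{1/8}$, and $|\alpha|=|\beta|$. By Lemma \ref{amp}(ii) these terms contribute
\[
\ll T^{-3/2}\int_{h''\ll1}\frac{dh}{|Nh|^{1/4}(1+|h'|)}\ll U^{-3}.\qedhere
\]
\end{proof}

We now choose a positive element of $\cC$. Let $V_1,V_2\geq0$ be smooth functions on $E_\infty$, supported in small balls about $0$ and $1$ respectively, with $V_1(0)V_2(1)>0$. Let $V_3\geq0$ be a nonzero Schwartz function on $\R$ such that $\widehat V_3(h'')=\int V_3(b)e^{2ibh''}db$ has compact support. For $p\in E_\infty$ and $b\in\R$ put
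\[
v_{p,b}(y)=\psi(by)\exp\Big(-\frac{iTy'}{r(p)}\Big)V_1\Big(\frac{y-p}U\Big),\qquad d\varpi=V_2\Big(\frac pT\Big)V_3(b)\frac{dp\,db}{U^2},
\]
and let
\[
\Psi_0=\int v_{p,b}\otimes\bar v_{p,b}\,d\varpi .
\]
The substitution $p=x+U\xi$ shows that $\Psi_0$ has the form \eqref{class}, with amplitude
\begin{equation}\label{amplitude}
\widehat V_3(h'')\int\exp\Big(\frac{iTh'}{r(x)}-\frac{iTh'}{r(x+U\xi)}\Big)V_1\Big(\frac h{2U}-\xi\Big)V_1\Big(-\frac h{2U}-\xi\Big)V_2\Big(\frac xT+\frac\xi U\Big)d\xi .
\end{equation}
Since $U^2=T$, the phase here is $O(|\xi||h'|/U)$ and has bounded derivatives in $(x/T,h'/U)$. So $\Psi_0\in\cC$. Also $\|F_{\Psi_0}\|_1\ll\int\|v_{p,b}\|^2d\varpi\ll1$.

\begin{lemma}\label{restrict}
We have $\int_{X_\Q}F_{\Psi_0}\ll T^\eps$.
\end{lemma}

\begin{proof}
Cover $X_\Q$ by finitely many Siegel sets. Let $g$ be a point of height $Y\gg1$ in one of them. Write $\mathfrak g=\delta\mathfrak h\oplus\mathfrak h$, and consider
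\[
(Z,Z')\mapsto F_{\Psi_0}^1\big(g\exp(Z/U)\exp Z'\big)
\]
for $Z\in\delta\mathfrak h$ and $Z'\in\mathfrak h$ in small fixed balls. Derivatives in $Z$ are expressed by $U^{-1}\mathfrak g$, and derivatives in $Z'$ by $\mathfrak h$, with smooth bounded coefficients. By Lemma \ref{stable}, each derivative of order at most $4$ is therefore a bounded combination of finitely many $F^1_\Psi$ with $\Psi\in\cC$.

The change of variables from $(Z,Z')$ to $G$ has Jacobian $\asymp U^{-3}$. The resulting map to $X$ is at most $O(Y^2)$ to one. So Sobolev's inequality in six variables and Lemma \ref{variance} give
\[
|F_{\Psi_0}^1(g)|^2\ll Y^2U^3\cdot U^{-3+\eps}.
\]
As $F^0_{\Psi_0}\ll1$, we obtain $F_{\Psi_0}(g)\ll YT^\eps$. We also have $F_{\Psi_0}\ll T^C$ trivially. Integrating $\min(YT^\eps,T^C)$ against $dY/Y^2$ proves the lemma.
\end{proof}

\begin{lemma}\label{weight}
For $|t-T|\leq U$ and $\eta\in\{0,1\}$ we have $\int\|J_{t,\eta}v_{p,b}\|^2d\varpi\gg T^{-3/2-\eps}$.
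\end{lemma}

\begin{proof}
The left side equals $\int_\R m(s)ds$, where
\[
m(s)=\int|J_{t,\eta}v_{p,b}(s)|^2d\varpi=\Lambda(n^-(s)\Psi_0)\geq0 .
\]
Here $\Lambda$ is the functional $v\otimes\bar v'\mapsto J_{t,\eta}v(0)\overline{J_{t,\eta}v'(0)}$. It is bounded by a fixed Sobolev norm. For $\Psi\in\cC$,
\[
\Lambda(\Psi)=\int_0^\infty\!\!\int_0^\infty\Psi(y,z)\,\omega_\infty^{1/2}(y/z)\,(y/z)^{it}\frac{dy\,dz}{(yz)^{3/2}}\ll\frac{TU}{T^3}=T^{-3/2}.
\]
On the support, with $y$ and $z$ real,
\[
e^{-iTh/x}\,\omega_\infty^{1/2}(y/z)\,(y/z)^{it}=\exp\big(i(t-T)h/x+O(1/U)\big).
\]
If the support of $V_1$ is small enough, then for $\Psi=\Psi_0$ both this phase and the phase in \eqref{amplitude} are at most $1/10$. Hence $m(0)\gg T^{-3/2}$.

We have $m^{(l)}(s)=\Lambda(n^-(s)(\mathsf f_1+\mathsf f_2)^l\Psi_0)$, and $(\mathsf f_1+\mathsf f_2)^l\Psi_0\in\cC$ by Lemma \ref{stable}. So $m^{(l)}(0)\ll_lT^{-3/2}$. Also $m^{(l)}(s)\ll_lT^C$ for $|s|\leq1$, with $C$ independent of $l$. Taylor's formula of sufficiently high order now gives $m(s)=m(0)+O(T^{-3/2-\eps})$ for $|s|\leq T^{-\eps}$. The lemma follows.
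\end{proof}

Finally, apply Lemma \ref{period} with $v=v_{p,b}$, and integrate against $d\varpi$. The left side is $O(T^\eps)$ by Lemma \ref{restrict}. On the right side we keep only the terms with $|t-T|\leq U$ and $|t_j-T|\leq U$, and use Lemma \ref{weight}. In this range $L(1+2it,\omega_\Q)\ll T^\eps$, and $L(1,\Ad u_j)\ll T^\eps$ by \cite{Iw}. Therefore
\[
\int_{|t-T|\leq T^{1/2}}\Big|L\Big(\frac12+it,\As\pi\Big)\Big|^2dt
+\sum_{|t_j-T|\leq T^{1/2}}\Big|L\Big(\frac12,\As\pi\times u_j\Big)\Big|\ll T^{3/2+\eps},
\]
where the sum is present when $\omega_\Q$ is trivial. The interval $[T,T+M]$ is covered by $O(MT^{-1/2})$ such windows. This proves Theorem \ref{main} for large $T$, and for bounded $T$ there is nothing to prove. \qed

\begin{thebibliography}{99}

\bibitem{Boot} A. Adve, J. Bonifacio, P. Kravchuk, D. Maz\'a\v c, S. Pal, A. Radcliffe and G. Rogelberg, \emph{Weyl bound for trilinear periods via conformal bootstrap}, arXiv:2508.20576.

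\bibitem{ALM} K. Aggarwal, W. H. Leung and R. Munshi, \emph{Short second moment bound and subconvexity for $GL(3)$ $L$-functions}, J. Eur. Math. Soc. \textbf{28} (2026), 4797--4871.

\bibitem{As} T. Asai, \emph{On certain Dirichlet series associated with Hilbert modular forms and Rankin's method}, Math. Ann. \textbf{226} (1977), 81--94.

\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. \textbf{172} (2010), 1679--1718.

\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. \textbf{174} (2011), 581--605.

\bibitem{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008), 321--339.

\bibitem{BJN} V. Blomer, S. Jana and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. \textbf{172} (2023), 1173--1234.

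\bibitem{CC} S.-Y. Chen and Y. Cheng, \emph{On Deligne's conjecture for certain automorphic $L$-functions for $GL(3)\times GL(2)$ and $GL(4)$}, Doc. Math. \textbf{24} (2019), 2241--2297.

\bibitem{DLY} A. Dasgupta, W. H. Leung and M. P. Young, \emph{The second moment of the $GL_3$ standard $L$-function on the critical line}, preprint, 2024.

\bibitem{Fl} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France \textbf{116} (1988), 295--313.

\bibitem{Han} A. Han, \emph{Subconvexity for $GL(3)\times GL(2)$ $L$-functions in the $GL(2)$ spectral aspect}, arXiv:2612.09870.

\bibitem{HB} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. \textbf{29} (1978), 443--462.

\bibitem{HB2} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{Hu} M. N. Huxley, \emph{Area, Lattice Points, and Exponential Sums}, Oxford University Press, 1996.

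\bibitem{Ic} A. Ichino, \emph{Trilinear forms and the central values of triple product $L$-functions}, Duke Math. J. \textbf{145} (2008), 281--307.

\bibitem{Iw} H. Iwaniec, \emph{The spectral growth of automorphic $L$-functions}, J. Reine Angew. Math. \textbf{428} (1992), 139--159.

\bibitem{Kr} M. Krishnamurthy, \emph{The Asai transfer to $GL_4$ via the Langlands--Shahidi method}, Int. Math. Res. Not. (2003), 2221--2254.

\bibitem{Li} X. Li, \emph{Bounds for $GL(3)\times GL(2)$ $L$-functions and $GL(3)$ $L$-functions}, Ann. of Math. \textbf{173} (2011), 301--336.

\bibitem{LNQ} Y. Lin, R. Nunes and Z. Qi, \emph{Strong subconvexity for self-dual $GL(3)$ $L$-functions}, Int. Math. Res. Not. (2023), 11453--11470.

\bibitem{Lo} H. Y. Loke, \emph{Trilinear forms of $\mathfrak{gl}_2$}, Pacific J. Math. \textbf{197} (2001), 119--144.

\bibitem{MSY} M. McKee, H. Sun and Y. Ye, \emph{Improved subconvexity bounds for $GL(2)\times GL(3)$ and $GL(3)$ $L$-functions by weighted stationary phase}, Trans. Amer. Math. Soc. \textbf{370} (2018), 3745--3769.

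\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem{Ne} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.

\bibitem{Nu} R. M. Nunes, \emph{On the subconvexity estimate for self-dual $GL(3)$ $L$-functions in the $t$-aspect}, preprint, 2017.

\bibitem{Pr} D. Prasad, \emph{Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors}, Compositio Math. \textbf{75} (1990), 1--46.

\bibitem{Ra} D. Ramakrishnan, \emph{Modularity of solvable Artin representations of $GO(4)$-type}, Int. Math. Res. Not. (2002), 1--54.

\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

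\end{thebibliography}

\end{document}
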